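\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{proposition*}{Proposition}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\w}[1]{\widetilde{#1}}
\newcommand{\lin}{\mathrm{lin}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\dd}{\mathrm{d}}

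\title{Linearizability of Singular Foliations:\\ Morita Invariance up to Finite Index, and Reeb Stability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Zambon proved that Hausdorff Morita equivalences preserve the linearizability of a singular foliation around a leaf. We extend this to correspondences given by arbitrary transverse maps, under a finite index condition on holonomy, by reducing linearizability to a fixed point problem on a slice. We then solve this problem when the holonomy group is compact: every singular foliation is linearizable around every embedded leaf with compact holonomy group. As a consequence, an isotropy Lie algebra forces linearizability at a point leaf if and only if it is semisimple of compact type.
\end{abstract}

\section{Introduction}

We study the structure of a \emph{singular foliation} near a leaf. Here a singular foliation is a locally finitely generated, involutive module $\cF$ of smooth vector fields \cite{AS}. Its first order approximation along an embedded leaf $L$ is a singular foliation $\cF_\lin$ on the normal bundle, and $\cF$ is \emph{linearizable} around $L$ if some tubular neighborhood identifies the two. A point $p\in L$ determines a Lie group $G$, the \emph{holonomy group} \cite{AS,Debord}, and a surjection $\pi_1(L,p)\to\pi_0(G)$. For a regular foliation $G$ is the usual discrete holonomy group.

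Two foliated manifolds are \emph{Hausdorff Morita equivalent} \cite{HME} if their foliations have the same pullback to a Hausdorff manifold, under two surjective submersions with connected fibers. Zambon \cite[Theorem~3.1]{Zambon} showed that such an equivalence preserves linearizability around embedded leaves. Our first result replaces all these conditions on the correspondence by transversality and a condition on one subgroup.

\begin{theorem*}[Theorem~\ref{thm:main}\,(i)]
Let $P$ be a manifold, possibly non-Hausdorff, and for $i=1,2$ let $f_i\colon P\to M_i$ be a map transverse to a singular foliation $\cF_i$, with $f_1^{-1}\cF_1=f_2^{-1}\cF_2$. Let $L_i\subset M_i$ be embedded leaves with holonomy groups $G_i$, and $\w L$ a connected component of both $f_1^{-1}(L_1)$ and $f_2^{-1}(L_2)$. Suppose that the image of $\pi_1(\w L)$ has finite index in $\pi_0(G_1)$ and in $\pi_0(G_2)$. Then $\cF_1$ is linearizable around $L_1$ if and only if $\cF_2$ is linearizable around $L_2$.
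\end{theorem*}

For a Hausdorff Morita equivalence both indices equal $1$. The index condition cannot be dropped, even for surjective submersions whose fibers have at most two points (Example~\ref{ex:index}). Part (ii) of the same theorem extends Zambon's result from leaves to all invariant submanifolds.

The reason for the invariance is the following criterion. In it $S$ is a slice at $p$, $\cT$ is the restriction of $\cF$ to $S$, and $I_p$ is the ideal of functions vanishing at $p$.

\begin{proposition*}[Proposition~\ref{prop:slice}]
$\cF$ is linearizable around $L$ if and only if $S$ carries an Euler-like vector field at $p$ which is preserved, modulo $I_p\cT$, by $\cT$ and by the holonomy of a finite index subgroup of $\pi_0(G)$.
\end{proposition*}

The passage from a finite index subgroup to the whole group is an average over a finite set. It is natural to ask whether one can average over a compact group instead, with no linearizable foliation given in advance. Our second result says that one can.

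\begin{theorem*}[Theorem~\ref{thm:reeb}]
A singular foliation is linearizable around every embedded leaf whose holonomy group is compact.
\end{theorem*}

For a compact leaf the linearization holds on saturated neighborhoods (Corollary~\ref{cor:reeb}). This is the local Reeb stability theorem for singular foliations. Androulidakis and Zambon asked in \cite[Section~5]{AZ1} which further hypotheses it requires; the answer is none. They proved in \cite[Proposition~4.12]{AZ2} that $\cF$ comes from a Lie groupoid proper at $p$ exactly when $G$ is compact \emph{and} $\cF$ is linearizable. Thus the linearization theorem for proper groupoids \cite{Zung,CS} applies only once the conclusion is known. Recently de Melo, Ribeiro dos Santos and Struchiner \cite{MRS} obtained Reeb stability for singular Riemannian foliations, where an adapted metric is part of the data. In the formal category, linearization and Levi theorems are due to Cerveau \cite{Cerveau} and to Laurent-Gengoux and Ryvkin \cite{LGR}, and neighborhoods of a leaf were classified by Fischer and Laurent-Gengoux \cite{FLG}.

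Our main tool, as in \cite{Cerveau,Zambon}, is the description of tubular neighborhoods by Euler-like vector fields. For proper Lie groupoids, a suitable Euler-like vector field is found by averaging \cite{Meinrenken}. In our setting the holonomy groupoid is not a manifold, $G$ is not known to act on the slice, and $\cF$ is not known to be closed in the $C^\infty$ topology. We work instead with a family of diffeomorphisms $\phi_g$, $g\in G$, which composes according to a possibly non-associative perturbation of the product of $G$. We find a substitute for the Haar measure by solving a linear integral equation.

The last section contains applications. One of them is the analog of Conn's theorem \cite{Conn}, which is posed as an open question in \cite{LLR}, together with its converse.

\begin{corollary*}[Corollary~\ref{cor:conn} and Proposition~\ref{prop:sharp}]
For a finite dimensional real Lie algebra $\g$, the following are equivalent:
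\begin{itemize}\itemsep=0pt
\item every singular foliation is linearizable at every point leaf with isotropy Lie algebra $\g$;
\item $\g$ is semisimple of compact type.
\end{itemize}
\end{corollary*}

\section{Singular foliations, linearization and holonomy}

This section fixes notation, gives a criterion for linearizability, and extracts from the holonomy groupoid the local data that we need. Everything is $C^\infty$. Manifolds are Hausdorff and second countable unless stated otherwise, and submanifolds are embedded.

\subsection{Singular foliations}

We regard a singular foliation $\cF$ on $M$ as a locally finitely generated, involutive subsheaf of the sheaf of vector fields. Taking compactly supported sections recovers the definition of \cite{AS}. We write $I_N$ for the sheaf of functions vanishing on a submanifold $N$.

A map $f\colon P\to M$ is \emph{transverse} to $\cF$ if it is transverse to all leaves. Let $f^*\cF$ be the sheaf of sections of $f^*TM$ spanned by the $Y\circ f$ with $Y\in\cF$. The \emph{pullback} of $\cF$ by a transverse map is the singular foliation
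\[
f^{-1}\cF:=\{Z:\dd f(Z)\in f^*\cF\}.
\]
A map $f'$ into $P$ is transverse to $f^{-1}\cF$ if and only if $f\circ f'$ is transverse to $\cF$, and then $(f\circ f')^{-1}\cF=f'^{-1}f^{-1}\cF$ \cite[Propositions~1.10 and~1.11]{AS}. These notions are local, so they make sense for non-Hausdorff $P$.

A \emph{slice} at $p$ is a small submanifold $S\cong\RR^d$ through $p=0$ whose tangent space is complementary to the leaf. Let $\cT$ be the pullback of $\cF$ to $S$; its elements vanish at $0$. The \emph{splitting theorem} identifies a neighborhood of $p$ with $D\times S$, where $D$ is a ball with coordinates $y_i$, so that $\cF$ is generated by the $\partial_{y_i}$ and by $\cT$ \cite[Section~1.2]{AZ1}. The \emph{isotropy Lie algebra} is $\g_p\cong\cT/I_p\cT$. Vector fields $Y_1,\dots,Y_r\in\cT$ representing a basis of $\g_p$ generate $\cT$ near $0$ \cite[Proposition~1.5]{AS}.

\subsection{A linearization criterion}

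A submanifold $N$ is \emph{invariant} if all elements of $\cF$ are tangent to it; embedded leaves are examples. Each $Y\in\cF$ then has a linear part $Y_\lin$, a fiberwise linear vector field on the normal bundle $\nu N$, and $(fY)_\lin=f|_N\,Y_\lin$. These generate a singular foliation $\cF_\lin$. A \emph{tubular neighborhood embedding} is an embedding into $M$ of a neighborhood of the zero section of $\nu N$ which induces the identity on $N$ and on $\nu N$. We call $\cF$ \emph{linearizable around $N$} if some such embedding pulls $\cF$ back to $\cF_\lin$.

A vector field $X$ is \emph{Euler-like} for $N$ if $X|_N=0$ and $X_\lin$ is the Euler vector field $E$. In that case there is a tubular neighborhood embedding which carries $E$ to $X$; see \cite{BLM} and \cite[Theorem~5.1]{HH}.

\begin{Definition}
An Euler-like vector field $X$ is \emph{linearizing} if $[X,\cF]\subset I_N\cF$.
\end{Definition}

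Since $X$ vanishes on $N$, it suffices to check this on generators of $\cF$. Affine combinations, with constant coefficients, of linearizing vector fields are linearizing. Elements of $I_N\cF$ vanish on $N$ and have zero linear part, and $[I_N\cF,\cF]\subset I_N\cF$. Hence
\begin{equation}\label{eq:stable}
X\text{ linearizing and } Z\in I_N\cF\quad\Longrightarrow\quad X+Z\text{ linearizing.}
\end{equation}

For leaves, the next statement is implicit in the proof of \cite[Proposition~2.20]{Zambon}, which extends \cite[Section~8]{Cerveau}.

\begin{Proposition}\label{prop:criterion}
$\cF$ is linearizable around an invariant submanifold $N$ if and only if there is a linearizing vector field on a neighborhood of $N$.
\end{Proposition}

\begin{proof}
``$\Rightarrow$'' The Euler vector field commutes with the generators of $\cF_\lin$.

``$\Leftarrow$'' We may assume that $M$ is a neighborhood of the zero section of $\nu N$ and that $E$ is linearizing. Let $\delta_\lambda$ be scalar multiplication by $\lambda$. Each point of $N$ has a neighborhood $W$, stable under $\delta_\lambda$ for $\lambda\in[0,1]$, on which $\cF$ has generators $Y_i$ with $[E,Y_i]=\sum_ja_{ij}Y_j$ and $a_{ij}\in I_N$. As $Y_i$ is tangent to $N$, the family $Y_i^\lambda:=\delta_\lambda^*Y_i$ extends smoothly to $\lambda=0$, with value $(Y_i)_\lin$. It satisfies
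\[
\frac{\dd}{\dd\lambda}Y_i^\lambda=\sum_j\frac{a_{ij}\circ\delta_\lambda}{\lambda}\,Y_j^\lambda ,
\]
and the coefficients are smooth on $[0,1]\times W$. The fundamental solution of this linear system is a smooth invertible matrix on $W$ which expresses the $Y_i$ in terms of the $(Y_j)_\lin$. So $\cF=\cF_\lin$ on~$W$.
\end{proof}

\subsection{The holonomy group}\label{subsec:hol}

We recall some material from \cite[Sections~2 and~3]{AS}; a summary is in \cite[Section~1.2]{AZ2}. A \emph{bisubmersion} is a manifold $U$ with submersions $\bs,\bt\colon U\to M$ such that
\begin{equation}\label{eq:bisub}
\bs^{-1}\cF=\bt^{-1}\cF=\Gamma(\ker\dd\bs)+\Gamma(\ker\dd\bt).
\end{equation}
A \emph{morphism} is a smooth map commuting with $\bs$ and $\bt$. The \emph{composition} of $U'$ and $U$ is the bisubmersion $U'\times_{\bs,\bt}U$. Through every point of $U$ there is a local section $b$ of $\bs$ such that $\bt\circ b$ is a local diffeomorphism preserving $\cF$; it is called a \emph{bisection}.

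If $Z_1,\dots,Z_n\in\cF$ represent a basis of $\cF/I_p\cF$, then a neighborhood $U_0$ of $(p,0)$ in $M\times\RR^n$ is a bisubmersion, with $\bs(x,a)=x$ and $\bt(x,a)=\exp(\sum a_iZ_i)(x)$. The finite compositions of such bisubmersions and of their inverses form the \emph{path holonomy atlas}. We call a bisubmersion \emph{admissible} if it locally admits morphisms to members of this atlas. We use the following two facts about the holonomy groupoid $H$.

\begin{itemize}
\item[(H1)] \cite{AS} Each admissible $U$ has a map $\sharp\colon U\to H$ commuting with $\bs$ and $\bt$, and $H$ is the topological quotient of the disjoint union of the members of the atlas. One has $\sharp(u)=\sharp(u')$ if and only if some local morphism sends $u$ to $u'$. On a composition, $\sharp(u',u)=\sharp(u')\sharp(u)$. On $U_0$, $\sharp(p,0)=1_p$.
\item[(H2)] (Debord \cite{Debord}, with \cite{AZ1}.) The source fiber $H_p$ is a connected manifold of dimension $\dim\cF/I_p\cF$, and $\sharp\colon\bs^{-1}(p)\to H_p$ is a submersion for every member of the atlas. The restriction of $H$ to the leaf $L$ through $p$ is a transitive Lie groupoid. Its isotropy group $G$ at $p$, the \emph{holonomy group}, has Lie algebra $\g_p$.
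\end{itemize}

Thus $\bt\colon H_p\to L$ is a connected principal $G$-bundle, and lifting loops from $1_p$ gives a surjective homomorphism $\pi_1(L,p)\to\pi_0(G)$.

From now on $L$ is embedded and $S$ is a slice with $S\cap L=\{p\}$. Following \cite[Section~2]{AZ2}, a \emph{holonomy germ representing $g\in G$} is a germ $\tau=\bt\circ b\colon(S,0)\to(S,0)$, where $b\colon S\to U$ is a section of $\bs$ over $S$, $U$ is admissible, $\sharp(b(0))=g$, and $\bt\circ b$ takes values in $S$. By functoriality of pullbacks, $\tau$ is transverse to $\cT$, hence a local diffeomorphism, and $\tau^{-1}\cT=\cT$.

We need holonomy germs in families. Put $U_S:=\bs^{-1}(S)\cap\bt^{-1}(S)$, and let $u\in U$ satisfy $\bs(u)=\bt(u)=p$. By \eqref{eq:bisub}, $\dd\bt(\ker\dd\bs)=\dd\bs(\ker\dd\bt)=T_pL$ at $u$. So near $u$ the set $U_S$ is a submanifold and $\bs,\bt\colon U_S\to S$ are submersions.

Moreover, $U_S$ is a bisubmersion for $\cT$. Indeed, $\bs^{-1}\cT$ and $\bt^{-1}\cT$ both equal the pullback of $\bs^{-1}\cF$ to $U_S$. An element $Z$ of this pullback can be written as $A+B$, with $\dd\bs(A)=0$ and $\dd\bt(B)=0$. Since $\dd\bs(B)=\dd\bs(Z)$ is tangent to $S$, the field $B$ is tangent to $U_S$, and hence so is $A$.

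\begin{Definition}
A \emph{chart} over an open set $V\subset G$ is a germ along $V\times\{0\}$ of a map $c\colon V\times S\to S$ which locally has the form $c=\bt\circ\kappa$. Here $\kappa$ is a diffeomorphism onto an open subset of $U_S$, for some admissible $U$, such that $\bs(\kappa(g,x))=x$ and $\sharp(\kappa(g,0))=g$.
\end{Definition}

We write $c_g:=c(g,\cdot)$; it is a holonomy germ representing $g$. If $c$ is a chart and $\mu(g,0)=g$, then $(g,x)\mapsto c(\mu(g,x),x)$ is also a chart. For $\xi\in T_gG$ we set
\[
\beta_\xi(g,x):=(\dd_xc_g)^{-1}\,\partial_\xi c(g,x)\in T_xS .
\]

\begin{Lemma}\label{lem:charts}\quad
\begin{enumerate}\itemsep=0pt
\item[(i)] Every element of $G$ lies in the domain of a chart. Near $1$ there is a chart with $c_1=\Id$.
\item[(ii)] For any chart, the three families $Y_j(x)$, $(c_g^*Y_j)(x)$ and $\beta_\xi(g,x)$, where $\xi$ runs over a frame of $TG$, span the same module over the smooth functions of $(g,x)$.
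\item[(iii)] If $c$, $c'$ are charts near $g_0$, then near $(g_0,0)$ we have $c(g,x)=c'(\mu(g,x),x)$ for a smooth $\mu$ with $\mu(g,0)=g$.
\item[(iv)] If $c$, $c'$, $c''$ are charts near $g_0$, $h_0$, $h_0g_0$, then near $(h_0,g_0,0)$ we have $c'_h(c_g(x))=c''(m(h,g,x),x)$ for a smooth $m$ with $m(h,g,0)=hg$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(i) For $U_0$, the submersion in (H2) is a local diffeomorphism, by dimension count. So $\sharp$ identifies the fiber of $\bs\colon(U_0)_S\to S$ over $0$, near $(p,0)$, with a neighborhood of $1\in G$. Trivializing this submersion so that $\kappa(1,x)=(x,0)$ gives a chart with $c_1=\Id$.

Given $g_0$, choose a bisection $b$ of a member $U_1$ of the atlas with $\sharp(b(p))=g_0$. Let $U$ be $U_0$ with the new target map $\bt\circ b\circ\bt$. The map $v\mapsto(b(\bt(v)),v)$ is a morphism from $U$ to the composition of $U_1$ and $U_0$. Hence $U$ is admissible, and over $(p,p)$ its map to $G$ is that of $U_0$ multiplied by $g_0$. Trivializing $\bs\colon U_S\to S$ gives a chart near $g_0$.

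(ii) The space $V\times S$, with $\bs(g,x)=x$ and $\bt=c$, is a bisubmersion for $\cT$. The kernels of $\dd\bs$ and $\dd\bt$ consist of the vectors $(\xi,0)$ and $(\xi,-\beta_\xi)$ respectively. Now intersect each of the three modules in \eqref{eq:bisub} with the vector fields of the form $(0,Z)$.

(iii) By (H1) there is a local morphism $F$ sending $\kappa(g_0,0)$ to $\kappa'(g_0,0)$. It maps $U_S$ to $U'_S$ and commutes with $\sharp$. Define $\mu$ by $F(\kappa(g,x))=\kappa'(\mu(g,x),x)$.

(iv) Argue in the same way with a local morphism from the composition of $U'$ and $U$ to $U''$, applied to the points $\bigl(\kappa'(h,c_g(x)),\kappa(g,x)\bigr)$.
\end{proof}

\section{Morita invariance}

We now state our extension of Zambon's theorem and the criterion behind it. Their proofs occupy the rest of the section.

\begin{Theorem}\label{thm:main}
Let $(M_1,\cF_1)$, $(M_2,\cF_2)$ be foliated manifolds and $P$ a possibly non-Hausdorff manifold. Let $f_i\colon P\to M_i$ be transverse to $\cF_i$, with $f_1^{-1}\cF_1=f_2^{-1}\cF_2$.
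\begin{enumerate}
\item[(i)] Let $L_i\subset M_i$ be embedded leaves with holonomy groups $G_i$, and $\w L$ a connected component of both $f_1^{-1}(L_1)$ and $f_2^{-1}(L_2)$. Suppose that the image of
\[
\pi_1(\w L)\to\pi_1(L_2)\to\pi_0(G_2)
\]
has finite index. If $\cF_1$ is linearizable around $L_1$, then $\cF_2$ is linearizable around $L_2$. If the image in $\pi_0(G_1)$ has finite index too, the converse holds.
\item[(ii)] Suppose that the $f_i$ are surjective submersions with connected fibers. Let $N_i\subset M_i$ be invariant submanifolds with $f_1^{-1}(N_1)=f_2^{-1}(N_2)$. Then $\cF_1$ is linearizable around $N_1$ if and only if $\cF_2$ is linearizable around $N_2$.
\end{enumerate}
\end{Theorem}

\begin{Proposition}\label{prop:slice}
Let $L$ be an embedded leaf, $(S,\cT)$ a slice at $p\in L$, and $\Gamma\subset\pi_0(G)$ a subgroup of finite index. Then $\cF$ is linearizable around $L$ if and only if there is a germ $X$ of Euler-like vector field for $\{p\}\subset S$ such that
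\begin{enumerate}\itemsep=0pt
\item[(a)] $[X,\cT]\subset I_p\cT$;
\item[(b)] $\tau^*X-X\in I_p\cT$ for all holonomy germs $\tau$ representing elements of $G$ with class in $\Gamma$.
\end{enumerate}
In (b) it suffices to test one germ $\tau$ for each element of $\Gamma$.
\end{Proposition}

\subsection{The sheaf of linearizing vector fields}

Let $N$ be an invariant submanifold. For $q\in N$, let $\cE_q$ be the set of germs at $q$ of linearizing vector fields, modulo $I_N\cF$. It is an affine space, possibly empty. These sets are the stalks of a sheaf $\cE$ on $N$, which we identify with its \'etal\'e space.

\begin{Lemma}\label{lem:section}
$\cF$ is linearizable around $N$ if and only if $\cE$ has a global section.
\end{Lemma}

\begin{proof}
By Proposition~\ref{prop:criterion}, it suffices to turn a section into a linearizing vector field near $N$. Represent the section by linearizing vector fields $X_j$ on open sets $W_j\subset M$ covering $N$. Take a partition of unity $\rho_j$ on $\bigcup_jW_j$ subordinate to the $W_j$, and put $X:=\sum_j\rho_jX_j$. Near a point of $N\cap W_i$ we have
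\[
X-X_i=\sum_j\rho_j(X_j-X_i)\in I_N\cF .
\]
So $X$ is linearizing near $N$, by \eqref{eq:stable}.
\end{proof}

Let $f\colon P\to M$ be transverse to $\cF$, with $P$ possibly non-Hausdorff. Then $f$ is transverse to $N$, and $\w N:=f^{-1}(N)$ is invariant for $f^{-1}\cF$. Let $\w\cE$ be the corresponding sheaf on $\w N$.

\begin{Lemma}\label{lem:pullback}
For every $u\in\w N$, the relation
\begin{equation}\label{eq:related}
\dd f(\w X)-X\circ f\in I_{\w N}\,f^*\cF
\end{equation}
defines an affine bijection $f_*\colon\w\cE_u\to\cE_{f(u)}$, $[\w X]\mapsto[X]$. These bijections form an isomorphism of sheaves $\w\cE\cong f^{-1}\cE$, and $(f\circ f')_*=f_*\circ f'_*$. If $N$ is a leaf, then $\cE$ is locally constant.
\end{Lemma}

\begin{proof}
Relation \eqref{eq:related} depends only on the classes of $\w X$ and $X$. By the chain rule it is compatible with composition. The other assertions are local. Use the splitting theorem at $f(u)$ to write $M=D\times S$. Since the $\partial_{y_i}$ are tangent to $N$, locally $N=D\times N_S$.

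We claim that, at any point $(y_0,x_0)\in N$, extending vector fields on $S$ constantly in $y$ gives a bijection onto $\cE_{(y_0,x_0)}$ from the stalk at $x_0$ of the sheaf of $(\cT,N_S)$. The constant extension of $Z$ lies in $I_N\cF$ if and only if $Z\in I_{N_S}\cT$. Hence it is linearizing if and only if $Z$ is, and the map is well defined and injective.

For surjectivity, let $X=\sum_ib_i\partial_{y_i}+X_y$ be linearizing, with $X_y$ a family of vector fields on $S$. The $b_i$ vanish on $N$, so by \eqref{eq:stable} we may discard the first sum. The condition $[\partial_{y_i},X]\in I_N\cF$ then reads
\[
\partial_{y_i}X_y=\sum_ja_{ij}(y,x)\,Y_j(x),\qquad a_{ij}\in I_N .
\]
Integrating along segments from $y_0$ gives $X_y-X_{y_0}\in I_N\cF$. This proves the claim. When $N$ is a leaf we have $N_S=\{0\}$, so $\cE$ is constant on $D$.

By transversality, the composition of $f$ with the projection to $S$ is a submersion at $u$. So near $u$ we can write $P=\w D\times S$ and $f(\w y,x)=(\alpha(\w y,x),x)$. Then $f^{-1}\cF$ is again the product foliation, $\w N=\w D\times N_S$, and the claim applies to $P$. If $\w X$ and $X$ are the constant extensions of $Z'$ and $Z$, then
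\[
\dd f(\w X)-X\circ f=\sum_iZ'(\alpha_i)\,\partial_{y_i}+(Z'-Z).
\]
The sum lies in $I_{\w N}f^*\cF$, because $Z'$ vanishes on $N_S$. Thus \eqref{eq:related} holds if and only if $Z'-Z\in I_{N_S}\cT$. In other words, both $\w\cE$ and $f^{-1}\cE$ are identified near $u$ with the pullback of the sheaf of $(\cT,N_S)$, and $f_*$ becomes the identity.
\end{proof}

\subsection{Monodromy, and the proofs}

Let $N=L$ be an embedded leaf. By Lemma~\ref{lem:pullback}, $\cE\to L$ is a covering space, so $\pi_1(L,p)$ acts on $\cE_p$. Applying the lemma to the inclusion $\iota\colon S\to M$, we identify $\cE_p$ with the space of germs of linearizing vector fields for $\cT$, modulo $I_p\cT$.

\begin{Lemma}\label{lem:monodromy}
The action of $\pi_1(L,p)$ on $\cE_p$ is affine and factors through $\pi_0(G)$. The class of $g\in G$ acts by $\tau_*$, where $\tau$ is any holonomy germ representing $g$.
\end{Lemma}

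\begin{proof}
Let $h\in H_p$, and write $h=\sharp(u)$ with $u$ in an admissible bisubmersion $U$. We have $\bs^{-1}\cF=\bt^{-1}\cF$ and $\bs^{-1}(L)=\bt^{-1}(L)$. So Lemma~\ref{lem:pullback}, applied at $u$, gives an affine bijection
\[
\theta_h:=\bt_*\circ(\bs_*)^{-1}\colon\ \cE_p\to\cE_{\bt(h)} .
\]
A morphism of bisubmersions is transverse to the pullback foliation and commutes with $\bs$ and $\bt$. By (H1) and functoriality, $\theta_h$ does not depend on $u$. If $\tau=\bt\circ b$ represents $g$, then $\bs\circ b=\iota$ and $\bt\circ b=\iota\circ\tau$, so $\theta_g\circ\iota_*=\iota_*\circ\tau_*$. In particular $\theta_{1_p}=\Id$.

Fix $\sigma\in\cE_p$. The map $u\mapsto\theta_{\sharp(u)}(\sigma)$ is continuous on $\bs^{-1}(p)\subset U$, because Lemma~\ref{lem:pullback} gives isomorphisms of sheaves. By (H2), $h\mapsto\theta_h(\sigma)$ is then a continuous map $H_p\to\cE$ over $L$. As $\cE_p$ is discrete, $\theta_g$ depends only on the component of $g\in G$. Finally, lift a loop at $p$ to a path $h(\lambda)$ in $H_p$ from $1_p$ to some $g\in G$. Then $\theta_{h(\lambda)}(\sigma)$ is the lift of the loop to $\cE$ starting at $\sigma$, and it ends at $\theta_g(\sigma)$.
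\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:slice}]
By Lemmas~\ref{lem:section} and~\ref{lem:monodromy}, $\cF$ is linearizable if and only if $\pi_0(G)$ has a fixed point in $\cE_p$. Conditions (a) and (b) say that $[X]\in\cE_p$ is fixed by $\Gamma$. Such a point has a finite $\pi_0(G)$-orbit, and the barycenter of this orbit is fixed by $\pi_0(G)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\cE_1$, $\cE_2$ be the sheaves of the two foliations.

(i) Lemma~\ref{lem:pullback} gives $f_1^{-1}\cE_1\cong f_2^{-1}\cE_2$ on $\w L$. A global section of $\cE_1$ therefore yields a continuous lift $\w L\to\cE_2$ of $f_2\colon\w L\to L_2$. Its value at a base point is fixed by the image of $\pi_1(\w L)$. Now apply Proposition~\ref{prop:slice}, with $\Gamma$ the image of this group in $\pi_0(G_2)$. The converse follows by symmetry.

(ii) Put $\w N:=f_i^{-1}(N_i)$. A section of $f_i^{-1}\cE_i$ is a continuous lift $\w N\to\cE_i$ of $f_i$. It is constant on the fibers of $f_i$, since they are connected and the stalks are discrete. As $\w N\to N_i$ is an open surjection, it descends to a section of $\cE_i$. Hence $\cE_i$ has a global section if and only if $f_i^{-1}\cE_i$ does. We conclude by Lemmas~\ref{lem:pullback} and~\ref{lem:section}.
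\end{proof}

\section{Compact holonomy}

\begin{Theorem}\label{thm:reeb}
Let $L$ be an embedded leaf of a singular foliation $\cF$. If the holonomy group $G$ of $L$ is compact, then $\cF$ is linearizable around $L$.
\end{Theorem}

We first glue the charts of Section~\ref{subsec:hol} into a single one, and then average. Throughout, $Y_1,\dots,Y_r$ represent a basis of $\cT/I_p\cT$, so that $r=\dim G$, and $Y_a:=\sum_ja_jY_j$ for $a\in\RR^r$.

\subsection{A global chart}

Let $c$ be a chart over $V$, let $\gamma\colon W\to V$ be a smooth map, and let $\psi\colon W\times S\to S$ be a germ along $W\times\{0\}$. A \emph{lift} of $\psi$ over an open set $W'\subset W$ is a germ along $W'\times\{0\}$ of a map $\mu$ to $V$ such that
\[
c(\mu(w,x),x)=\psi(w,x),\qquad\mu(w,0)=\gamma(w).
\]
Lifts need not be unique, but they can be interpolated. The key point is the period bounding lemma \cite{Yorke}, which also underlies \cite{Debord}.

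\begin{Lemma}\label{lem:glue}
If $\psi$ has lifts over $W_1$ and over $W_2$, then it has a lift over $W_1\cup W_2$.
\end{Lemma}

\begin{proof}
By Lemma~\ref{lem:charts}\,(ii) and a partition of unity on $V$, there are vector fields $\w Y_j$ near $V\times\{0\}$, tangent to the fibers $V\times\{x\}$, with $\dd c(\w Y_j)=Y_j\circ c$. Put $\w Y_a:=\sum_ja_j\w Y_j$. Suppose that $\w Y_a$ vanishes at $(g,0)$. Then $c_g^*Y_a$ is a combination of the $\beta_\xi(g,\cdot)\in\cT$ with coefficients vanishing at $0$. Hence $Y_a\in I_p\cT$, and so $a=0$. Therefore the $\w Y_j$ form a frame of $TV$ along $V\times\{0\}$.

Let $\mu_1$, $\mu_2$ be the two lifts. Over $W_1\cap W_2$, the implicit function theorem gives a unique smooth germ $a=a(w,x)$ with $a(w,0)=0$ and
\[
(\mu_2(w,x),x)=\exp\bigl(\w Y_a\bigr)(\mu_1(w,x),x).
\]
Here $a$ is held constant while taking the flow. Applying $c$, we see that $y=\psi(w,x)$ is a fixed point of $\exp(Y_a)$.

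For small $a$ and $y$ this forces $Y_a(y)=0$. Indeed, the trajectory $y(\lambda)$, $\lambda\in[0,1]$, stays in a region where $\|\dd Y_a\|\le1/3$. From $\ddot y=\dd Y_a(\dot y)$ we get
\[
|\dot y(\lambda)-\dot y(0)|\le\bigl(e^{1/3}-1\bigr)|\dot y(0)|\le\tfrac12|\dot y(0)| .
\]
Since $\int_0^1\dot y\,\dd\lambda=0$, it follows that $\dot y(0)=0$.

Consequently $c$ is constant along the curve $\lambda\mapsto\exp(\lambda\w Y_a)(\mu_1(w,x),x)$. Take a partition of unity $\{1-\chi,\chi\}$ subordinate to $\{W_1,W_2\}$. The formula
\[
(\mu(w,x),x):=\exp\bigl(\chi(w)\w Y_a\bigr)(\mu_1(w,x),x)
\]
defines a lift over $W_1\cap W_2$. It extends by $\mu_1$ outside the support of $\chi$, and by $\mu_2$ outside the support of $1-\chi$.
\end{proof}

\begin{Proposition}\label{prop:global}
If $G$ is compact, there are a chart $\phi$ over all of $G$, with $\phi_1=\Id$, and a germ along $G\times G\times\{0\}$ of a smooth map $m\colon G\times G\times S\to G$ such that
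\begin{equation}\label{eq:m}
\phi_h(\phi_g(x))=\phi_{m(h,g,x)}(x),\qquad m(h,g,0)=hg .
\end{equation}
\end{Proposition}

\begin{proof}
Let $c$, $c'$ be charts defined near compact sets $A,A'\subset G$. By Lemmas~\ref{lem:charts}\,(iii) and~\ref{lem:glue}, near $(A\cap A')\times\{0\}$ we have $c(g,x)=c'(\mu(g,x),x)$ with $\mu(g,0)=g$. Write $\mu(g,x)=g\exp(\zeta(g,x))$ with $\zeta(g,0)=0$. Multiply $\zeta$ by a compactly supported function of $g$ equal to $1$ near $A\cap A'$, and reparametrize $c'$ by the resulting map. The new chart near $A'$ agrees with $c$ near $A\cap A'$. So the two glue to a chart near $A\cup A'$, which equals $c$ near $A$.

Cover $G$ by finitely many compact sets lying in domains of charts, and start from a chart with $c_1=\Id$. Induction gives $\phi$. By Lemma~\ref{lem:charts}\,(iv), the map $\psi(h,g,x)=\phi_h(\phi_g(x))$ has local lifts, for the chart $\phi$ and $\gamma(h,g)=hg$. As $G\times G$ is compact, Lemma~\ref{lem:glue} gives a global lift $m$.
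\end{proof}

We do not assert that $m$ is associative, or that $\phi$ is an action.

\subsection{A substitute for the Haar measure}

From now on $G$ is compact, and integrals are taken over $G$ with respect to the bi-invariant probability measure. All identities hold for $x$ in a sufficiently small neighborhood of $0$. By compactness, this neighborhood can be chosen independently of the group variables.

\begin{Lemma}\label{lem:neumann}
Let $K(g,k,x)$ be smooth with $K(g,k,0)=0$, and put $(K_xb)(g):=\int K(g,k,x)b(k)\,\dd k$. Then $1-K_x$ is invertible on $C(G)$ for small $x$. If $a(g,x)$ is smooth, then so is $b(\cdot,x):=(1-K_x)^{-1}a(\cdot,x)$, as a function of $(g,x)$, and $b(\cdot,0)=a(\cdot,0)$.
\end{Lemma}

\begin{proof}
The map $x\mapsto K_x$ is smooth into the bounded operators on $C(G)$, and $K_0=0$. So $1-K_x$ is invertible for small $x$, and $x\mapsto b(\cdot,x)$ is smooth into $C(G)$. The identity $b=a+K_xb$ then shows that $b$ is jointly smooth.
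\end{proof}

For small $x$, the map $h\mapsto m(h,g,x)$ is $C^1$-close to a right translation, so it is a diffeomorphism of $G$. Let $k\mapsto n(k,g,x)$ be its inverse, and $J(k,g,x)$ the Jacobian of this inverse. Then
\begin{equation}\label{eq:J}
n(k,g,0)=kg^{-1},\qquad J(k,g,0)=1,\qquad\int J(k,g,x)\,\dd k=1 .
\end{equation}

\begin{Proposition}\label{prop:weight}
There is a smooth function $\omega(k,x)$, with $\omega(k,0)=1$, such that for all $B\in C(G)$
\begin{equation}\label{eq:weight}
\iint\omega(h,\phi_g(x))\,B(m(h,g,x))\,\dd h\,\dd g=\int\omega(k,x)\,B(k)\,\dd k .
\end{equation}
\end{Proposition}

\begin{proof}
Substituting $h=n(k,g,x)$, the left-hand side becomes $\int(R\omega)(k,x)B(k)\,\dd k$, where
\[
(R\omega)(k,x):=\int\omega\bigl(n(k,g,x),\phi_g(x)\bigr)\,J(k,g,x)\,\dd g .
\]
We have to solve $R\omega=\omega$.

\emph{Solving up to an error.} We look for a solution of the form $\omega(k,x)=v(k,y)$ with $y=\phi_k(x)$. By \eqref{eq:m}, $\phi_{n(k,g,x)}(\phi_g(x))=\phi_k(x)=y$ for every $g$. Therefore
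\[
(R\omega)(k,x)=\int v\bigl(n(k,g,x),y\bigr)\,J(k,g,x)\,\dd g=\int\rho(k,h,y)\,v(h,y)\,\dd h .
\]
In the last step we put $x=\phi_k^{-1}(y)$ and changed variables by $g\mapsto h=n(k,g,x)$. This map is a diffeomorphism, since it is $C^1$-close to the measure preserving map $g\mapsto kg^{-1}$. The kernel $\rho$ is smooth, and $\rho(k,h,0)=1$. Note that $y$ is now only a parameter.

By Lemma~\ref{lem:neumann} there is a smooth $v$, with $v(k,0)=1$, such that
\[
v(k,y)-\int\bigl(\rho(k,h,y)-1\bigr)\,v(h,y)\,\dd h=1 .
\]
Setting $\eta(y):=\int v(h,y)\,\dd h-1$, we obtain
\begin{equation}\label{eq:error}
(R\omega)(k,x)=\omega(k,x)+\eta(\phi_k(x)).
\end{equation}

\emph{The error vanishes.} Define $\Lambda(x):=\int\omega(k,x)\,\eta(\phi_k(x))\,\dd k$. By \eqref{eq:m} and \eqref{eq:error},
\begin{align}
\int\Lambda(\phi_g(x))\,\dd g&=\iint\omega(h,\phi_g(x))\,\eta\bigl(\phi_{m(h,g,x)}(x)\bigr)\,\dd h\,\dd g\notag\\
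&=\int(R\omega)(k,x)\,\eta(\phi_k(x))\,\dd k=\Lambda(x)+\int\eta(\phi_k(x))^2\,\dd k .\label{eq:max}
\end{align}
Let $O(x):=\{\phi_g(x):g\in G\}$. This is a compact set containing $x$, and it is small when $x$ is small. Since $h\mapsto m(h,g,x)$ is onto, $O(\phi_g(x))=O(x)$.

Fix a small $x_0$, and choose $x\in O(x_0)$ at which $\Lambda|_{O(x_0)}$ is maximal. The left-hand side of \eqref{eq:max} is then at most $\Lambda(x)$. So $\eta$ vanishes on $O(x)=O(x_0)$, and in particular at $x_0$.
\end{proof}

\subsection{Averaging the Euler vector field}

Consider smooth families $Z(w,x)\in T_xS$ of vector fields, with $w$ in a compact manifold. We write $Z\equiv Z'$ if, for $x$ near $0$,
\[
Z(w,x)-Z'(w,x)=\sum_ja_j(w,x)\,Y_j(x),\qquad a_j\text{ smooth},\quad a_j(w,0)=0 .
\]
This relation is preserved by multiplication by smooth functions of $(w,x)$, by substitutions $w=w(w',x)$, and by integration and differentiation in the parameters. By Lemma~\ref{lem:charts}\,(ii), it is also preserved by pullback under $\phi_g$, with $g$ as an additional parameter. All these operations are performed on the coefficients $a_j$, so we never need $\cT$ to be closed.

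For a vector field $Z$ on $S$, put $\widehat Z(g,x):=(\phi_g^*Z)(x)$.

\begin{Lemma}\label{lem:compose}
If $Z(0)=0$, then $(\phi_g^*\phi_h^*Z)(x)\equiv\widehat Z(m(h,g,x),x)$.
\end{Lemma}

\begin{proof}
Put $z:=(\phi_g^*\phi_h^*Z)(x)$, $k:=m(h,g,x)$ and $\xi:=\dd_xm(z)\in T_kG$. Differentiating \eqref{eq:m} in $x$, in the direction $z$, gives
\[
Z(\phi_k(x))=\dd_x\phi_k(z)+\partial_\xi\phi(k,x).
\]
Applying $(\dd_x\phi_k)^{-1}$, we get $\widehat Z(k,x)=z+\beta_\xi(k,x)$. Now $\xi$ depends smoothly on $(h,g,x)$, and it vanishes for $x=0$ because $z$ does. So $\beta_\xi(k,x)\equiv0$ by Lemma~\ref{lem:charts}\,(ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reeb}]
Let $E$ be the Euler vector field of $S\cong\RR^d$, and define
\[
X(x):=\int\omega(k,x)\,\widehat E(k,x)\,\dd k .
\]
Each $\phi_k^*E$ is Euler-like and $\omega(k,0)=1$, so $X$ is Euler-like. We check conditions (a) and (b) of Proposition~\ref{prop:slice}, with $\Gamma=\pi_0(G)$.

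\emph{$X$ agrees with its average.} By Lemma~\ref{lem:compose},
\[
\widehat X(g,x)=\int\omega(h,\phi_g(x))\,(\phi_g^*\phi_h^*E)(x)\,\dd h\equiv\int\omega(h,\phi_g(x))\,\widehat E(m(h,g,x),x)\,\dd h .
\]
Integrate over $g$, and apply \eqref{eq:weight} to the components of $\widehat E(\cdot,x)$. This gives
\begin{equation}\label{eq:harmonic}
\int\widehat X(g,x)\,\dd g\equiv X(x).
\end{equation}

\emph{$X$ is invariant.} Pull back \eqref{eq:harmonic} by $\phi_g$ and use Lemma~\ref{lem:compose} again:
\[
\widehat X(g,x)\equiv\int(\phi_g^*\phi_h^*X)(x)\,\dd h\equiv\int\widehat X(m(h,g,x),x)\,\dd h=\int J(k,g,x)\,\widehat X(k,x)\,\dd k .
\]
Put $\Delta(g,x):=\widehat X(g,x)-X(x)$. By the last identity in \eqref{eq:J} we have $\Delta(g,x)\equiv\int J(k,g,x)\Delta(k,x)\,\dd k$. By \eqref{eq:harmonic} we have $\int\Delta(k,x)\,\dd k\equiv0$. So, with $K(g,k,x):=J(k,g,x)-1$,
\[
(1-K_x)\Delta(\cdot,x)=\sum_ja_j(\cdot,x)\,Y_j(x)
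\]
for smooth functions $a_j$ with $a_j(\cdot,0)=0$. The operator $K_x$ acts only on the group variable, and $Y_j(x)$ does not depend on this variable. Hence Lemma~\ref{lem:neumann} gives
\begin{equation}\label{eq:invariant}
(\phi_g^*X-X)(x)=\sum_jb_j(g,x)\,Y_j(x),\qquad b_j(\cdot,x):=(1-K_x)^{-1}a_j(\cdot,x),
\end{equation}
where $b_j$ is smooth and $b_j(\cdot,0)=0$.

\emph{Conclusion.} Differentiate \eqref{eq:invariant} at $g=1$ in a direction $\xi$. Since $\phi_1=\Id$, we get $[\beta_\xi(1,\cdot),X]\in I_p\cT$. The vector fields $\beta_\xi(1,\cdot)$ generate $\cT$, by Lemma~\ref{lem:charts}\,(ii), so (a) holds. Each $\phi_g$ is a holonomy germ representing $g$, so \eqref{eq:invariant} gives (b).
\end{proof}

\section{Applications and examples}

We draw some consequences of Theorems~\ref{thm:main} and~\ref{thm:reeb}, and then test their hypotheses.

\subsection{Restrictions to slices}

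Taking $\Gamma$ trivial in Proposition~\ref{prop:slice}, and applying Proposition~\ref{prop:criterion} to $\cT$, we obtain the following.

\begin{Corollary}\label{cor:slice}
Let $L$ be an embedded leaf whose holonomy group has finitely many components, for instance a leaf with finite fundamental group. Then $\cF$ is linearizable around $L$ if and only if its restriction to a slice is linearizable.
\end{Corollary}

In \cite[Corollary~4.15]{Zambon} this is proved for foliations induced by a Hausdorff, source connected Lie groupoid whose restriction to the slice is source connected. Those assumptions force the holonomy group to be connected \cite[Remark~4.13]{Zambon}.

\subsection{Stability and compact isotropy}

\begin{Corollary}\label{cor:reeb}
Let $L$ be a compact leaf with compact holonomy group $G$. Then $L$ has arbitrarily small saturated neighborhoods which are isomorphic, as foliated manifolds, to disc bundles in $\nu L\cong(H_p\times\nu_pL)/G$ with the foliation $\cF_\lin$.
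\end{Corollary}

\begin{proof}
By \cite[Section~4]{AZ2}, $\cF_\lin$ is induced by a linear action on $\nu L$ of the restriction of $H$ to $L$, and this action identifies $\nu L$ with $(H_p\times\nu_pL)/G$. A $G$-invariant inner product on $\nu_pL$ thus gives a fiber metric whose sphere bundles are tangent to $\cF_\lin$. Small closed disc bundles lie in the domain of the embedding given by Theorem~\ref{thm:reeb}. The images of small sphere bundles are compact invariant submanifolds, hence unions of leaves.
\end{proof}

\begin{Corollary}\label{cor:proper}
Suppose that $H$ is proper, i.e., that preimages of compact sets under $(\bt,\bs)\colon H\to M\times M$ are compact. Then every leaf is closed and embedded, and $\cF$ is linearizable around it.
\end{Corollary}

\begin{proof}
The set $H_p$ is closed in $H$, so its subspace topology is the quotient topology from the source fibers of the atlas. By (H2), this is its manifold topology. Hence $G$ is a compact Lie group and $\bt\colon H_p\to M$ is proper. It follows that the injective immersion $L=H_p/G\to M$ is proper, so it is a closed embedding. Now apply Theorem~\ref{thm:reeb}.
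\end{proof}

\begin{Corollary}\label{cor:conn}
Suppose that $\g_p$ is semisimple of compact type. Then a neighborhood of $p$ in a slice, saturated for $\cT$, is isomorphic to a ball in $T_pS$ foliated by the linear action of $\g_p$. If moreover the leaf $L$ through $p$ is embedded and $\pi_1(L)$ is finite, then $\cF$ is linearizable around $L$.
\end{Corollary}

\begin{proof}
The point $p$ is a leaf of $\cT$. Its holonomy group is a whole source fiber, so by (H2) it is connected, with Lie algebra $\g_p$. By Weyl's theorem it is compact. Apply Corollary~\ref{cor:reeb} to $\cT$, and then Corollary~\ref{cor:slice} to $\cF$.
\end{proof}

\subsection{Sharpness}

\begin{Example}\label{ex:index}
On $(\RR/\ZZ)\times\RR$, let $\cF$ be generated by $\partial_\theta+y^2\partial_y$, and let $L=\{y=0\}$. The slice foliation is zero, and $G\cong\ZZ$ is generated by $\tau(y)=y/(1-y)$. A germ with derivative $1$ which preserves an Euler-like vector field is linear in the associated coordinate, hence equal to the identity. So $\cF$ is not linearizable around $L$, by Proposition~\ref{prop:slice}.

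The projection $f\colon(0,2)\times\RR\to(\RR/\ZZ)\times\RR$ is a surjective submersion whose fibers have at most two points. The leaf $f^{-1}(L)$ is simply connected, so $f^{-1}\cF$ is linearizable around it by Corollary~\ref{cor:slice}. Thus the finite index hypothesis in Theorem~\ref{thm:main} cannot be omitted, nor replaced by finiteness of the fibers.
\end{Example}

We end with the converse of Corollary~\ref{cor:conn}. The use of flat perturbations in the semisimple case follows an idea of Guillemin and Sternberg \cite{GS}; see also \cite{CG}.

\begin{Proposition}\label{prop:sharp}
Let $\g$ be a finite dimensional real Lie algebra which is not semisimple of compact type. Then there is a singular foliation with a point leaf at which it has isotropy Lie algebra $\g$ and is not linearizable.
\end{Proposition}

\begin{proof}
We construct vector fields $Y_a$ vanishing at the origin of a vector space, linear in $a\in\g$, such that $[Y_a,Y_b]=-Y_{[a,b]}$ and $a\mapsto(Y_a)_\lin$ is injective. They generate a singular foliation $\cF$. The map $a\mapsto-Y_a$ is an isomorphism $\g\to\cF/I_0\cF$, since elements of $I_0\cF$ have zero linear part.

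\emph{Case 1: $\g$ is not semisimple.} There is a finite dimensional module $W$ with $H^1(\g,W)\neq0$. Otherwise all finite dimensional modules would be completely reducible, so $\g$ would be reductive, and $H^1(\g,\RR)=0$ would make it semisimple. By Ado's theorem we may add a summand so that $W$ is faithful. Let $c\colon\g\to W$ be a cocycle which is not a coboundary. On $W\times\RR$ put
\[
Y_a(w,t):=\bigl(aw+t^2c(a),\,0\bigr).
\]
The bracket relation is the cocycle identity. Since $c$ is not a coboundary, the common zero set of $\cF$ is $W^\g\times\{0\}$. That of $\cF_\lin$ is $W^\g\times\RR$, which has larger dimension. So $\cF$ is not linearizable.

\emph{Case 2: $\g$ is semisimple and not compact.} Embed $\g$ in $\mathfrak{gl}_N(\RR)$ by the adjoint representation. By the Cartan decomposition, $\g$ contains a nonzero element $h$ that is diagonalizable over $\RR$. Choose the basis so that $h$ is diagonal and $h_{11}\neq0$.

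Let $\Omega\subset\mathfrak{gl}_N(\RR)$ be the open set of matrices with $N$ distinct real eigenvalues. For $x\in\Omega$, let $v$ be a unit eigenvector for the largest eigenvalue. For $A\in\mathrm{GL}_N(\RR)$ and $a\in\g$ put
\[
\sigma(A,x):=\log|Av|,\qquad\sigma_a(x):=\langle av,v\rangle .
\]
These functions are smooth, and $\sigma(AB,x)=\sigma(A,BxB^{-1})+\sigma(B,x)$.

Put $x_j:=j^{-1}\mathrm{diag}(N,\dots,1)$ for $j\ge1$. Using bump functions of the characteristic polynomial, choose conjugation invariant smooth functions $f_j\ge0$ on $\mathfrak{gl}_N(\RR)$, with support in $\Omega$ and $f_j(x_j)=1$. For each $j$, the formula
\[
A\cdot(x,t):=\bigl(AxA^{-1},\,t+f_j(x)\sigma(A,x)\bigr)
\]
is a smooth action on $\mathfrak{gl}_N(\RR)\times\RR$. Hence the vector fields
\[
Y_a(x,t):=\bigl([a,x],\,\kappa_a(x)\bigr)
\]
satisfy the bracket relation when $\kappa_a=f_j\sigma_a$. This relation is a linear differential equation on $\kappa$. So it also holds for $\kappa_a:=\sum_j\varepsilon_jf_j\sigma_a$, where the $\varepsilon_j>0$ are so small that the series converges in $C^\infty$ for all $a$ in a basis of $\g$.

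Each term of the series vanishes near $0$, so $(Y_a)_\lin=([a,x],0)$. This depends injectively on $a$, as $\g$ has trivial center. The function $t$ is a first integral of $\cF_\lin$. If $\cF$ were linearizable, it would have a first integral $u$ near the origin with $\dd_0u=\dd t$. But $[h,x_j]=0$ and $\kappa_h(x_j)=h_{11}\sum_i\varepsilon_if_i(x_j)\neq0$. So $Y_h(x_j,0)$ is a nonzero multiple of $\partial_t$, and $\partial_tu(x_j,0)=0$ for all large $j$. Letting $j\to\infty$ gives a contradiction.
\end{proof}

\end{document}
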